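# Almost exponential lower bounds for Borsuk's problem and for colouring ball packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite sets in $\mathbb R^d$ that cannot be partitioned into fewer than $\exp(d/\log^C d)$ parts of smaller diameter. All previous lower bounds for Borsuk's problem were of the form $\exp(O(\sqrt d))$. The same method gives packings of congruent balls in $\mathbb R^d$ whose contact graphs have chromatic number $\exp(d^{1-o(1)})$. There the previous lower bounds were linear in $d$. Both quantities are at most $\exp(O(d))$, so the exponent of $d$ is optimal in both results.

## 1. Introduction

Which graphs are contact graphs of ball packings in $\mathbb R^d$? No characterization is known for $d\ge3$, so one studies extremal parameters. Glazyrin [Gl] bounds the largest average degree. A closely related parameter is the largest chromatic number $\chi_{\rm ball}(d)$, studied by Maehara [Ma] and by Bagchi and Datta [BD] as the higher-dimensional form of the four colour problem.

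A smallest ball of a packing has at most $\tau_d$ neighbours, where $\tau_d$ is the kissing number. Hence $\chi_{\rm ball}(d)\le\tau_d+1\le2^{(0.401+o(1))d}$ by [KL]. The average degree can be exponential, by the codes of [ABV], but the known lower bounds for the chromatic number are only linear. Chen [Ch] obtained $q^3+1$ colours in dimension $q^3-q^2+q$. Ismailescu, Lee and Lee [ILL] recently obtained $\chi_{\rm ball}(d)\ge2d$ for infinitely many $d$.

Contact graphs of congruent balls are the graphs of minimum distances of finite point sets. The same colouring question for maximum distances is Borsuk's problem [Bo]. Let $b(d)$ be the least number of parts of smaller diameter into which every bounded set of positive diameter in $\mathbb R^d$ can be partitioned. Kahn and Kalai [KK] disproved Borsuk's conjecture $b(d)=d+1$ by showing that $b(d)\ge1.2^{\sqrt d}$ for large $d$. The base was raised to $1.2255$ by Raigorodskii [Ra], and recently to $1.37+o(1)$ by Akhiiarov, Koshelev, Kupavskii and Raigorodskii [AKKR]. Schramm [Sc] and Bourgain and Lindenstrauss [BL] proved $b(d)\le(\sqrt{3/2}+o(1))^d$. The gap between $\sqrt d$ and $d$ in the exponent has been open since 1993; see the survey [Ka].

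We nearly close both gaps. A *binary linear code* is a subspace of $\mathbb F_2^d$, viewed as a subset of $\{0,1\}^d\subset\mathbb R^d$.

**Theorem 1.** There is a constant $C$ such that, for all large $d$, some binary linear code in $\{0,1\}^d$ cannot be partitioned into fewer than $\exp(d/\log^Cd)$ parts of smaller diameter. In particular,
$$b(d)\ge\exp\big(d/\log^Cd\big).$$

**Theorem 2.** There is a constant $C$ such that, for all large $d$, there is a finite packing of congruent balls in $\mathbb R^d$ whose contact graph has chromatic number at least
$$\exp\big(d\,e^{-C\sqrt{\log d}}\big).$$
The centres can be taken to form a binary linear code.

Thus $b(d)=\exp(d^{1-o(1)})$ and $\chi_{\rm ball}(d)=\exp(d^{1-o(1)})$. We do not prove a lower bound of the form $c^d$ for either quantity.

### The method

A codeword consists of blocks. Its weight is proportional to the number of nonzero blocks, with a small correction for each block that violates a certain algebraic identity. Either the identity holds in every block, or it fails in so many blocks that the word cannot have extremal weight.

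A word that satisfies the identity carries a certificate bounding *its own* number of zero blocks. This determines the extremal weight exactly. The certificate is computed in odd characteristic, in such a way that no polynomial of low degree in characteristic two separates the extremal words from the zero word. The polynomial method then gives a large chromatic number.

Several ingredients are borrowed.

- The rank bound is that of Croot, Lev and Pach [CLP], used as in Green's work on Sárközy's theorem [Gr].
- Checking products by multiplying codewords is standard in secret sharing; see [CC].
- Hiding a congruence in a flow on an expander, and the closure operation used to analyse it, come from proof complexity [BGIP, AlR].
- Lemma 7 is a version of the quantum codes of Panteleev and Kalachev [PK].
- Identity (5) is a form of a lemma of Hegedűs [He], in the tradition of Frankl and Wilson [FW].

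Apart from textbook facts, the only result used without proof is the existence of the Garcia–Stichtenoth curves [GS].

Section 2 contains two general lemmas, and Section 3 states the key proposition. Sections 4 and 5 deduce the theorems from it. Sections 6 and 7 prove it. Throughout, $|v|$ is the number of nonzero coordinates of a vector $v$, and $[n]=\{1,\dots,n\}$.

## 2. Two general lemmas

Let $\mathbb K$ be the algebraic closure of $\mathbb F_2$, and let $V$ be a finite $\mathbb F_2$-vector space. Every function $V\to\mathbb K$ is a unique multilinear polynomial in the coordinates. Its degree does not depend on the choice of affine coordinates.

**Definition.** A set $S\subset V$ is *$\Delta$-adherent* if every function $V\to\mathbb K$ of degree at most $\Delta$ that vanishes on $S$ also vanishes at $0$.

Suppose that $S$ is $\Delta$-adherent, that $\Phi:V\to V'$ has coordinates of degree at most $2$, and that $\Phi(0)=0$. Then $\Phi(S)$ is $(\Delta/2)$-adherent, both in $V'$ and in any subspace that contains it.

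Let $\mathrm{Cay}(V,S)$ be the graph on $V$ in which $x$ and $y$ are adjacent when $x+y\in S$.

**Lemma 3.** If $S\subset V\setminus\{0\}$ is $\Delta$-adherent and $\dim V=v$, then $\mathrm{Cay}(V,S)$ has chromatic number at least $\frac12\exp(\Delta^2/2v)$.

*Proof.* On functions of degree at most $\Delta$, evaluation at $0$ is a linear combination of evaluations at points of $S$. So there is $F:V\to\mathbb K$, supported on $S\cup\{0\}$, such that $F(0)=1$ and $\sum_xF(x)G(x)=0$ whenever $\deg G\le\Delta$.

The sum of a function over $V$ is its coefficient of $x_1\cdots x_v$. Taking $G$ to be the monomial complementary to a top-degree monomial of $F$, we see that $\deg F<v-\Delta$.

Each monomial of $F(x+y)$ therefore has degree less than $(v-\Delta)/2$ in $x$ or in $y$. So the matrix $(F(x+y))_{x,y\in V}$ has rank at most
$$2\sum_{i<(v-\Delta)/2}\binom vi\le2^{v+1}e^{-\Delta^2/2v},$$
by Hoeffding's inequality. Its principal submatrix on an independent set is an identity matrix. The same quantity therefore bounds the size of every colour class. ∎

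**Lemma 4.** Let $\Sigma$ be a finite $\mathbb F_2$-vector space and let $0\in\Omega\subset\Sigma$. Let $\kappa$ be a positive integer with $|\sum_{u\in\Omega}\psi(u)|\le\kappa$ for every nontrivial character $\psi:\Sigma\to\{\pm1\}$. For each $\varepsilon\in\{\pm1\}$ there is a linear map $\iota:\Sigma\to\mathbb F_2^{2\kappa|\Sigma|}$ with
$$|\iota(c)|=\frac{\kappa|\Sigma|}2\Big(\mathbf 1[c\ne0]+\frac\varepsilon\kappa\,\mathbf 1[c\notin\Omega]\Big).$$

*Proof.* Put $m_\psi=\kappa+\varepsilon\sum_{u\in\Omega}\psi(u)$. For $\psi\ne1$ this is an integer in $[0,2\kappa]$. Let $\iota$ list the linear form corresponding to each $\psi\neq1$ exactly $m_\psi$ times, and pad with zeros. Then $|\iota(c)|=\frac12\sum_\psi m_\psi(1-\psi(c))$, where the trivial character may be included in the sum. By orthogonality,
$$\sum_\psi(1-\psi(c))=|\Sigma|\,\mathbf 1[c\ne0],\qquad \sum_\psi\sum_{u\in\Omega}\big(\psi(u)-\psi(u+c)\big)=|\Sigma|\,\mathbf 1[c\notin\Omega].$$
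The formula follows. ∎

## 3. The key proposition

**Proposition 5.** There is a constant $C_0$ with the following property. Let $n$ be a sufficiently large power of two, and let $k\le n/\log^4n$ be a power of two. Then there are

- a coordinate space $X$ over $\mathbb F_2$ of dimension at most $n\log^{C_0}n$, with first coordinates $a_1,\dots,a_n$, and
- a set $W\subset X$ defined by at most $n\log^{C_0}n$ equations $f_j(x)g_j(x)=h_j(x)$, where $f_j,g_j,h_j$ are linear forms,

such that the following hold, with $T(x)=\{i\in[n]:a_i(x)=0\}$.

**(a)** Every $x\in W$ satisfies $T(x)=[n]$ or $k\le|T(x)|\le5k$.

**(b)** Let $Y,E_1,\dots,E_n$ be finite $\mathbb F_2$-vector spaces, and let $z_i:X\oplus Y\to E_i$ be linear maps. Assume that
$$\text{the map }Y\to\prod_{i\in T}E_i,\quad y\mapsto(z_i(0,y))_{i\in T},\quad\text{is onto whenever }|T|\le6k.\tag{$*$}$$
Then, for $\tau=k$ and for $\tau=5k$, the set
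$$S_\tau=\{(x,y):\ x\in W,\ |T(x)|=\tau,\ z_i(x,y)=0\text{ for all }i\in T(x)\}$$
is $(k/\log^2n)$-adherent in $X\oplus Y$.

Note that $0\notin S_\tau$, since $T(0)=[n]$. In the applications, the blocks of a word are divided into $n$ groups, and $a_i=0$ announces that the $i$-th group is zero.

## 4. Proof of Theorem 1

### Parameters

Let $q=32^2$. By [GS], for every power $\nu$ of $32$ there is a smooth projective geometrically irreducible curve over $\mathbb F_q$ with genus at most $\nu$ and at least $31\nu$ rational points.

Given a large $d$, let $\nu$ be the largest power of $32$ with $54q^{15}\nu\le d$. Let $n$ be the largest power of two with $n\log^{C_0}n\le\nu$. Let $k$ be the largest power of two with $k\le n/\log^4n$. Take $X$ and $W$ from Proposition 5.

Choose the following distinct rational points on the curve:

- a point $\infty$;
- a point $R_j$ for each of the at most $\nu$ equations of $W$;
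- three sets $\mathcal P_1,\mathcal P_2,\mathcal P_3$ of $9\nu$ points each.

Put $\mathcal P=\mathcal P_1\cup\mathcal P_2\cup\mathcal P_3$ and $N=|\mathcal P|=27\nu$. Partition $\mathcal P$ into groups $B_1,\dots,B_n$ of size $N/n$.

Let $\mathcal L$ and $\mathcal L'$ be the Riemann–Roch spaces of $13\nu\cdot\infty$ and $26\nu\cdot\infty$. Both have dimension $O(\nu)$, and $\mathcal L\cdot\mathcal L\subset\mathcal L'$. By Riemann–Roch, a function in $\mathcal L$ can take arbitrary prescribed values at any $11\nu$ rational points other than $\infty$. A nonzero function in $\mathcal L'$ has at most $26\nu$ zeros.

### An adherent set

Let $V$ be the $\mathbb F_2$-vector space of tuples $(x,A_1,A_2,A_3)\in X\times\mathcal L^3$ such that
$$A_l(P)=a_i(x)\ \ (P\in\mathcal P_l\cap B_i),\qquad A_1(R_j)=f_j(x),\qquad A_2(R_j)=g_j(x).\tag1$$
Each $A_l$ is prescribed at no more than $10\nu$ points. So the projection $V\to X$ is onto, and we identify $V$ with $X\oplus Y$, where $Y$ is its kernel.

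Let $z_i$ list the values $A_m(P)$ for all $l\ne m$ and all $P\in B_i\cap\mathcal P_l$. For large $n$, any $6k$ groups contain at most $\nu$ points in total. Interpolation at $11\nu$ points therefore gives $(*)$. Hence $S_k\subset V$ is $(k/\log^2n)$-adherent.

### The code

Let $\widehat V$ be the space of tuples $(x,A,H)$, where $(x,A)\in V$ and $H=(H_{lm})_{1\le l,m\le3}\in(\mathcal L')^9$, that satisfy the linear conditions
$$H_{12}(R_j)=h_j(x),\qquad H_{lm}(P)=A_m(P)\ \ (P\in\mathcal P_l).\tag2$$
Then $\dim\widehat V=O(\nu)$. Call an element of $\widehat V$ *honest* if $H_{lm}=A_lA_m$ for all $l,m$.

The *block* of an element at $P\in\mathcal P$ is
$$c_P=\big((A_l(P))_l,\ (H_{lm}(P))_{l,m}\big)\in\Sigma=\mathbb F_q^{12}.$$
Let $\Omega=\{((u_l)_l,(u_lu_m)_{l,m}):u\in\mathbb F_q^3\}$. Apply Lemma 4 to every block, with $\kappa=|\Omega|=q^3$ and $\varepsilon=-1$, and pad with zeros. This gives a linear map $\widehat V\to\mathbb F_2^d$. The Hamming weight of the image of an element is a fixed positive multiple of
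$$\mathrm{wt}=\#\{P:c_P\ne0\}-q^{-3}\,\#\{P:c_P\notin\Omega\}.$$

**Claim.** Every element of $\widehat V$ has $\mathrm{wt}\le N(1-k/n)$.

If the element is not honest, some $H_{lm}-A_lA_m$ is a nonzero function in $\mathcal L'$. Then at least $\nu$ blocks lie outside $\Omega$. So $\mathrm{wt}\le N-\nu/q^3\le N(1-k/n)$ for large $n$.

Suppose that the element is honest. Then all its blocks lie in $\Omega$. Conditions (1) and (2) at the points $R_j$ give $x\in W$. At a point $P\in\mathcal P_l\cap B_i$ they give
$$A_l(P)=a_i(x),\qquad a_i(x)A_m(P)=A_m(P)\quad(m=1,2,3).$$
So $c_P=0$ if and only if $a_i(x)=0$. Hence $\mathrm{wt}=N(1-|T(x)|/n)$, and Proposition 5(a) proves the claim.

### Conclusion

Let $(x,A)\in S_k$. Then $x\in W$, and all three functions $A_m$ vanish on $B_i$ for $i\in T(x)$. So $(x,A,(A_lA_m)_{l,m})$ satisfies (2). It is an honest element of the maximum weight $N(1-k/n)$.

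The set $\widehat S$ of these elements is the image of $S_k$ under a quadratic map fixing $0$. It is therefore $(k/2\log^2n)$-adherent in $\widehat V$.

Squared Euclidean distance on $\{0,1\}^d$ is Hamming distance. Thus adjacent vertices of $\mathrm{Cay}(\widehat V,\widehat S)$ are mapped to points whose distance is the diameter of the code. A partition of the code into parts of smaller diameter pulls back to a proper colouring of this graph. By Lemma 3, the number of parts is at least
$$\tfrac12\exp\Big(\frac{k^2}{8\log^4n\cdot\dim\widehat V}\Big)\ge\exp\big(d/\log^Cd\big),$$
because $\dim\widehat V=O(d)$ and $k\ge d/\log^{O(1)}d$. ∎

## 5. Proof of Theorem 2

For the minimum distance, the correction in Lemma 4 must outweigh all the zero blocks of a dishonest word. We therefore need functions that vanish on much less than a $q^{-1/2}$ fraction of the points. We use polynomials evaluated at random points.

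Let $m$ be large, and put
$$t=2^m,\qquad q=t^4,\qquad N=t^{m+5},\qquad M=t^{m-6}.$$
Let $\mathcal L_j$ be the space of polynomials over $\mathbb F_q$ in $m$ variables of degree less than $jt$ in each variable.

**Lemma 6.** There are points $P_1,\dots,P_N,R_1,\dots,R_M\in\mathbb F_q^m$ such that:

1. a polynomial in $\mathcal L_2$ can take arbitrary prescribed values at any $M$ of these points;
2. every nonzero polynomial in $\mathcal L_6$ vanishes at no more than $N/(8t^2)$ of the points $P_i$.

*Proof.* Choose the points independently and uniformly.

A nonzero element of $\mathcal L_6$ vanishes at a random point with probability at most $6mt/q=6m/t^3$. Put $u=N/(8t^2)=t^{m+3}/8$. The probability of at least $u$ zeros among the $P_i$ is at most $\binom Nu(6m/t^3)^u\le(48em/t)^u\le2^{-u}$. Since $\log_2|\mathcal L_6|=4m\,6^mt^m=o(u)$, property 2 holds with probability $1-o(1)$.

For $E\subset\mathbb F_q^m$, let $\operatorname{rk}E$ be the dimension of the restriction of $\mathcal L_1$ to $E$. Every monomial with exponents less than $q$ has the form $F_0F_1^tF_2^{t^2}F_3^{t^3}$ with $F_i\in\mathcal L_1$. These monomials span all functions on $E$, and taking $t$-th powers is an automorphism of $\mathbb F_q$. Hence $|E|\le(\operatorname{rk}E)^4$. (Compare the closure bounds of [NW].) In particular, given at most $j$ points, at most $j^4$ points fail to increase their rank. A random point does so with probability at most $(j/t^m)^4$.

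If property 1 fails, then some $j\le M$ of the chosen points, say $p_1,\dots,p_j$, satisfy a relation $\sum_i\gamma_iF(p_i)=0$ for all $F\in\mathcal L_2$, with every $\gamma_i\ne0$. Since $\mathcal L_1\cdot\mathcal L_1\subset\mathcal L_2$, the evaluation vectors of $\mathcal L_1$ form a totally isotropic subspace for a nondegenerate bilinear form on $\mathbb F_q^j$. So these points have rank at most $j/2$, and at least $j/2$ of them fail to increase the rank of their predecessors. The probability that this happens for some choice of points is at most
$$\sum_{j=1}^M\binom{2N}j2^j\Big(\frac j{t^m}\Big)^{2j}\le\sum_{j\ge1}\Big(\frac{4eNM}{t^{2m}}\Big)^j=\sum_{j\ge1}\Big(\frac{4e}t\Big)^j=o(1).\qquad∎$$

### An adherent set

Put $n=t^{m-8}$, $k=t^{m-22}$ and $s=tn$. Take $X$ and $W$ from Proposition 5. For large $m$, both $\dim X$ and the number of equations are at most $s$. Partition the points $P_1,\dots,P_N$ into groups $B_1,\dots,B_n$ of size $t^{13}$. Put $Y=\mathbb F_2^s$ and $V=X\oplus Y$.

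Choose independent uniformly random linear maps $z_i':V\to\mathbb F_2^{4t}$ for $i\in[n]$. With probability at least $1-2^{-2s}$, their common kernel is zero. For each $i$ and each coordinate $z$ of $z_i'$, append the equation $a_iz=z$ to the equations of $W$. We obtain at most $5s\le M/2$ equations $f_jg_j=h_j$ on $V$. Assign the point $R_j$ to the $j$-th equation.

Fix $\vartheta\in\mathbb F_4\setminus\mathbb F_2\subset\mathbb F_q$. By Lemma 6 there is an $\mathbb F_2$-linear map $v\mapsto A_v^0$ from $V$ to $\mathcal L_2$ with
$$A^0_v(R_j)=f_j(v)+\vartheta g_j(v).$$
Let $\Lambda$ be a uniformly random $\mathbb F_2$-linear map from $Y$ to the space of elements of $\mathcal L_2$ that vanish at all the assigned points $R_j$. For $v=(x,y)$ put
$$A_v=A_v^0+\Lambda(y),\qquad z_i(v)=\big(z_i'(v),\,A_v|_{B_i}\big).$$

Let $|T|\le6k$. The groups indexed by $T$ contain at most $M/2$ points. By Lemma 6, $y\mapsto(z_i(0,y))_{i\in T}$ is therefore a uniformly random linear map. Its target has dimension at most $6k(4t+4mt^{13})\le s/2$, so it fails to be onto with probability at most $2^{-s/2}$. There are at most $2^n=2^{s/t}$ sets $T$.

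We may thus fix the random choices so that $(*)$ holds and the $z_i'$ have zero common kernel. Then $S_{5k}$ is $(k/\log^2n)$-adherent.

### The code

Let
$$\widehat V=\{(v,H)\in V\times\mathcal L_6:\ H(R_j)=f_j(v)+g_j(v)+h_j(v)\text{ for every equation }j\}.$$
Call $(v,H)$ *honest* if $H=A_v^3$. For $f,g\in\mathbb F_2$ we have $(f+\vartheta g)^3=f+g+fg$. So $(v,A_v^3)$ belongs to $\widehat V$ exactly when $v$ satisfies all the equations.

The block at $P\in B_i$ is
$$c_P=(a_i(x),A_v(P),H(P))\in\Sigma=\mathbb F_2\times\mathbb F_q^2.$$
Let $\Omega=\{(a,u,u^3):a\in\mathbb F_2,\ u\in\mathbb F_q\}$. Weil's bound gives
$$\Big|\sum_{u\in\mathbb F_q}(-1)^{\operatorname{Tr}(\gamma u+\gamma'u^3)}\Big|\le2\sqrt q\qquad\text{for }(\gamma,\gamma')\ne(0,0).$$
So Lemma 4 applies with $\kappa=4t^2$, and we take $\varepsilon=+1$. We obtain a linear map from $\widehat V$ to a binary space of dimension $16t^{m+15}\le t^{m+16}$. The Hamming weight of the image is a fixed positive multiple of
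$$\mathrm{wt}=\#\{P:c_P\ne0\}+\frac1{4t^2}\#\{P:c_P\notin\Omega\}.$$

**Claim.** Every nonzero element of $\widehat V$ has $\mathrm{wt}\ge N(1-5k/n)$.

If the element is not honest, then $H-A_v^3$ is a nonzero element of $\mathcal L_6$. So at least $N(1-\frac1{8t^2})$ blocks lie outside $\Omega$, and these blocks are nonzero. Hence
$$\mathrm{wt}\ge N\Big(1-\frac1{8t^2}\Big)\Big(1+\frac1{4t^2}\Big)\ge N.$$

If the element is honest and nonzero, then $v\ne0$, $x\in W$, and $z_i'(v)=0$ for all $i\in T(x)$. The $z_i'$ have zero common kernel, so $T(x)\ne[n]$. Proposition 5(a) gives $|T(x)|\le5k$. All blocks in groups with $a_i(x)=1$ are nonzero, which proves the claim.

### Conclusion

The set $\widehat S=\{(v,A_v^3):v\in S_{5k}\}$ lies in $\widehat V$, and its elements have $\mathrm{wt}=N(1-5k/n)$. Centre a ball at each codeword, with radius half the minimum Euclidean distance. By the claim, distinct elements of $\widehat V$ give distinct codewords, and the contact graph of the packing contains $\mathrm{Cay}(\widehat V,\widehat S)$.

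Squaring is $\mathbb F_2$-linear, so $v\mapsto A_v^2\cdot A_v$ is quadratic. Hence $\widehat S$ is $t^{m-23}$-adherent. Also $\dim\widehat V\le2s+4m(6t)^m\le t^{m+3}$. By Lemma 3, the chromatic number is at least $\exp(t^{m-50})$.

Given $d$, take the largest $m$ with $2^{m(m+16)}\le d$, and pad the code with zeros. Then $d\le t^{m+19}$ and $t\le2^{\sqrt{\log_2d}}$. So $t^{m-50}\ge d\cdot2^{-69\sqrt{\log_2d}}$. ∎

## 6. Expanders and a pair of sparse codes

It remains to prove Proposition 5. From now on $n$ is large, $p$ is a prime with $n<p<2n$, and $D=4\lceil c\log n\rceil$ for a large absolute constant $c$.

Let $\sqrt n\le\ell\le n$. There are nonzero $\gamma_1,\dots,\gamma_{D/2}\in\mathbb Z_\ell$ such that the $D$-regular multigraph $\Gamma_\ell$ on $\mathbb Z_\ell$, with an edge from $i$ to $i+\gamma_j$ for each pair $(i,j)$, has all nontrivial eigenvalues at most $D/100$ in absolute value. Indeed, these eigenvalues are $\sum_j2\cos(2\pi u\gamma_j/\ell)$ for $u\ne0$, so random $\gamma_j$ work by Hoeffding's inequality and a union bound, as in [ARo]. The standard spectral estimates give:

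- **(E1)** A set $U$ of at most $\ell/100$ vertices spans at most $D|U|/100$ edges.
- **(E2)** At least $0.49D|U|$ edges leave any set $U$ of at most $\ell/2$ vertices. In particular, $\Gamma_\ell$ is connected.

The next lemma follows the construction and argument of [PK]. We include a proof because we need it uniformly in $p$.

**Lemma 7.** There are subspaces $Z_0\subsetneq Z\subset\mathbb F_p^n$ such that:

1. $\dim Z/Z_0\le D$;
2. each of $Z$ and $Z_0^\perp$ is defined by at most $n$ linear equations, each in at most $D+2$ variables;
3. every vector in $Z\setminus Z_0$ or in $Z_0^\perp\setminus Z^\perp$ has weight greater than $n/(1000D^3)$.

*Proof.* Let $\ell=\lfloor n/D\rfloor$. Let $F$ be the space of $\mathbb F_p$-valued functions on the edges of $\Gamma_\ell$, and let $F'=(\mathbb F_p^{D/4})^{\mathbb Z_\ell}$. Translation by $1$ acts on both spaces. Call it $\theta$, and put $\nabla=1-\theta$. A nonzero $\theta$-invariant vector has weight at least $\ell$.

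Order the edges at each vertex in a translation-invariant way. Define $B:F\to F'$ by applying a fixed $(D/4)\times D$ Vandermonde matrix with distinct nodes to the values around each vertex. Then $B$ commutes with $\theta$. Each row and each column of $B$ has at most $D$ nonzero entries. We claim that
$$|f|\le\ell/200\ \Rightarrow\ |f|\le D|Bf|,\qquad\quad |h|\le\ell/200\ \Rightarrow\ |h|\le D|B^{\mathsf T}h|.\tag3$$

For the first statement, let $U$ be the set of endpoints of edges in the support of $f$. By (E1), $|f|\le D|U|/100$. So at most $8|f|/D\le0.08|U|$ vertices meet more than $D/4$ of these edges. At every other vertex of $U$ the vector $Bf$ is nonzero, since any $D/4$ columns of the Vandermonde matrix are independent. Thus $|Bf|\ge0.92|U|\ge|f|/D$.

For the second statement, let $U$ be the set of vertices at which $h\ne0$. Each of them makes a nonzero contribution to $B^{\mathsf T}h$ on more than $3D/4$ edges. Cancellation is possible only on edges inside $U$. By (E1), $|B^{\mathsf T}h|\ge(\frac34-\frac1{50})D|U|\ge|h|$. This proves (3).

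In $F\oplus F'$ define
$$Z=\{(u,v):Bu=\nabla v\},\qquad Z_0=\{(\nabla h,Bh):h\in F\}\subset Z.$$
Their orthogonal complements are
$$Z_0^\perp=\{(u,v):\nabla^{\mathsf T}u+B^{\mathsf T}v=0\},\qquad Z^\perp=\{(B^{\mathsf T}h,-\nabla^{\mathsf T}h):h\in F'\}.$$
Counting dimensions gives
$$\dim Z/Z_0=\dim(\ker B\cap\ker\nabla)+\dim(\ker B^{\mathsf T}\cap\ker\nabla^{\mathsf T}).$$
The spaces of invariant vectors in $F$ and $F'$ have dimensions $D/2$ and $D/4$. Hence $D/4\le\dim Z/Z_0\le3D/4$.

Put $L=\ell/(600D^2)$, and let $(u,v)\in Z$ have weight at most $L$. We show that $(u,v)\in Z_0$. Set $u_j=(1+\theta+\dots+\theta^{j-1})u$. Then $Bu_j=(1-\theta^j)v$ has weight at most $2L$. If $|u_j|\le2DL$, then $|u_{j+1}|\le3DL\le\ell/200$, and (3) improves this to $|u_{j+1}|\le2DL$. So $|u_j|\le2DL$ for all $j$.

The vector $u_\ell$ is invariant and has weight less than $\ell$, so it is zero. Thus $u=\nabla h$ for some $h$, and $u_j=(1-\theta^j)h$. Subtract an invariant vector from $h$ so that $0$ is a most frequent value of $h$ on each orbit of coordinates. Then
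$$|h|\le\frac1\ell\sum_{j=1}^\ell|(1-\theta^j)h|\le2DL.$$
Now $v-Bh$ is invariant and has weight at most $L+2D^2L<\ell$. So it is zero, and $(u,v)\in Z_0$.

The same argument with $B^{\mathsf T}$ and $\theta^{-1}$, applied to $(-v,u)$, shows that every $(u,v)\in Z_0^\perp$ of weight at most $L$ lies in $Z^\perp$.

Finally, pad the vectors of $Z$ and $Z_0$ with zeros, from length $3D\ell/4$ to length $n$. Properties 1 and 3 are preserved, and property 2 follows from the displayed equations. ∎

## 7. Proof of Proposition 5

### 7.1. The construction

Put $\mathcal C=Z\times Z_0^\perp$ and $\mathcal C_0=Z_0\times Z^\perp$. We view their elements as words of length $n$ over $\mathbb F_p^2$. The quadratic form $Q(\zeta,\zeta')=\sum_i\zeta_i\zeta_i'$ is constant on each coset of $\mathcal C_0$ in $\mathcal C$. Since $Z\ne Z_0$, there is $\alpha^*\in\mathcal C$ with $Q(\alpha^*)=1$.

Put $\mathcal C_1=\mathcal C_0+\mathbb F_p\alpha^*$. Choose a linear form $\sigma$ on $(\mathbb F_p^2)^n$ with $\sigma(\mathcal C_0)=0$ and $\sigma(\alpha^*)=1$. Then $Q=\sigma^2$ on $\mathcal C_1$, and $\mathcal C_1$ has codimension at most $2D$ in $\mathcal C$.

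Let $c_0=n-5k$ and $(c_1,\dots,c_r)=(1,1,2,4,\dots,2k)$. The subset sums of $c_1,\dots,c_r$ are exactly $0,1,\dots,4k$. For $a\in\{0,1\}^n$ and $\alpha=(\alpha^0,\dots,\alpha^r)\in\mathcal C^{r+1}$, consider the following conditions over $\mathbb F_p$:
$$\begin{gathered}\alpha^j\in\mathcal C_1,\qquad Q(\alpha^j)=\sigma(\alpha^j),\qquad Q(\alpha^0-\alpha^j)=\sigma(\alpha^0-\alpha^j)\qquad(0\le j\le r),\\ \sum_ia_i=\sum_{j=0}^rc_j\sigma(\alpha^j).\end{gathered}\tag4$$

They force every $\sigma(\alpha^j)$ to be $0$ or $1$, and all of them to be $0$ if $\sigma(\alpha^0)=0$. Both sides of the last equation are then integers in $[0,n]$, and $p>n$. So (4) implies that the integer $\sum_ia_i$ is $0$ or lies in $[n-5k,n-k]$.

Write $\alpha_i=(\alpha_i^0,\dots,\alpha_i^r)$. Each scalar equation in (4) is a sum over $i$ of terms that involve only $(a_i,\alpha_i)$. So (4) has the form
$$\sum_{i=1}^n\beta_i(a_i,\alpha_i)=0\in\mathbb F_p^\rho,\qquad\rho=O(\log^2n),$$
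where each $\beta_i$ is a polynomial map of degree at most $2$ with $\beta_i(0,0)=0$.

Identify $[n]$ with the vertex set of $\Gamma=\Gamma_n$, and let $\mathcal E$ be its set of oriented edges. For $\varphi:\mathcal E\to\mathbb F_p^\rho$, let $\partial\varphi(i)$ be the inflow minus the outflow at $i$. A *witness* is a triple $(a,\alpha,\varphi)$ with $a\in\{0,1\}^n$, $\alpha\in\mathcal C^{r+1}$ and
$$\partial\varphi(i)=\beta_i(a_i,\alpha_i)\quad\text{for all }i.$$
Since $\Gamma$ is connected, $(a,\alpha)$ extends to a witness if and only if (4) holds. The zero triple is a witness.

By the *data at site $i$* we mean $a_i$, $\alpha_i$ and the values of $\varphi$ on the edges at $i$. Put $w=D+2$. By Lemma 7, witnesses are defined by $n\log^{O(1)}n$ equations of degree at most $2$, each involving data at no more than $w$ sites.

Write each $\mathbb F_p$-variable in binary. Test each range condition and each equation by its own AND/NOT circuit of size $\log^{O(1)}n$. Encode a witness by the list of all input bits and gate values, beginning with $a$, and add modulo $2$ the corresponding list for the zero witness. Let $W\subset X$ be the set of encodings.

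The set $W$ is defined by the gate equations and the conditions that all circuits accept. These equations have no constant terms, because $0\in W$. So each has the form $fg=h$ with linear forms $f,g,h$, possibly zero. This proves the size bounds and part (a).

We identify witnesses with their encodings. **On $W$, each coordinate of $X$ is a function of the data at no more than $w$ sites.**

### 7.2. Functions of few sites

Call $K\subset[n]$ *closed* if every vertex outside $K$ has fewer than $D/4$ edges to $K$. Every set $J$ has a smallest closed superset $\operatorname{cl}J$, obtained by repeatedly adding a vertex with at least $D/4$ edges to the current set. The operation $\operatorname{cl}$ is monotone. Moreover,
$$|\operatorname{cl}J|\le2|J|\qquad\text{if }|J|\le3k.$$
Otherwise, after $|J|$ additions we would have $2|J|$ vertices spanning at least $D|J|/4$ edges, contrary to (E1).

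We use the following notation.

- $\mathcal R_K$ is the algebra of functions $W\to\mathbb K$ that depend only on the data at sites in $K$.
- $W_T=\{x\in W:T(x)=T\}$.
- $\pi_U=\prod_{i\in U}(1+a_i)$, computed in $\mathbb K$. It is the indicator function of $U\subset T(x)$.

For $\phi:[n]\to\mathbb F_p^\rho$, the edge function $\partial^{\mathsf T}\phi$ records the differences of $\phi$ along the edges. In each coset of the image of $\partial^{\mathsf T}$, fix an edge function $\xi$ supported on as few edges as possible, and call it the *leader* of the coset.

Call a linear functional $\eta$ on $\mathcal C^{r+1}$ *light* if it can be written using the variables $\alpha_i$ at no more than $5k$ sites. Fix a primitive $p$-th root of unity $\omega\in\mathbb K$. Let $\Psi$ be the family of functions
$$\psi_{\eta,\xi}=\omega^{\eta(\alpha)+\langle\xi,\varphi\rangle}$$
on $W$, where $\eta$ is light and $\xi$ is a leader.

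**Lemma 8.** If $k\le|T|\le5k$, then the family $\Psi$ is linearly independent on $W_T$.

*Proof.* Let $a$ have zero set $T$. Choose bits $\epsilon_0=1,\epsilon_1,\dots,\epsilon_r$ with $\sum_jc_j\epsilon_j=n-|T|$. Every $\alpha$ in the coset $\mathcal A=(\epsilon_j\alpha^*)_j+\mathcal C_0^{r+1}$ satisfies (4). For each such $\alpha$, the flows that complete $(a,\alpha)$ to a witness form a coset of $\ker\partial$.

Suppose that $\sum\gamma_{\eta,\xi}\psi_{\eta,\xi}=0$ on $W_T$. Distinct leaders give distinct characters of $\ker\partial$. By linear independence of characters, for each $\xi$ we have $\sum_\eta\gamma_{\eta,\xi}\,\omega^{\eta(\alpha)}=0$ on $\mathcal A$.

It now suffices to show that distinct light functionals have distinct restrictions to $\mathcal C_0^{r+1}$. Suppose that $\eta-\eta'$ vanishes there. It is given by $2(r+1)$ coefficient vectors of weight at most $10k\le n/(1000D^3)$. Those acting on a factor $Z$ lie in $Z_0^\perp$, and those acting on a factor $Z_0^\perp$ lie in $Z$. By Lemma 7 they lie in $Z^\perp$ and $Z_0$, respectively. So $\eta=\eta'$ on $\mathcal C^{r+1}$. ∎

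**Lemma 9.** If $K$ is closed and $|K|\le5k$, then $\mathcal R_K$ is spanned by the functions $\pi_U\psi$ with $U\subset K$ and $\psi\in\Psi\cap\mathcal R_K$.

*Proof.* Let $\xi$ be supported on edges that meet $K$, and let $\xi'=\xi+\partial^{\mathsf T}\phi$ be its leader. We first show that $\phi$ can be chosen with support in $K$.

Both $\xi$ and $\xi'$ are supported on at most $D|K|$ edges. So at most $2D|K|$ edges join different level sets of $\phi$. By (E2), the level sets other than a largest one have total size at most $4|K|/0.49\le9|K|$. After subtracting a constant, we may assume that $|\operatorname{supp}\phi|\le9|K|\le n/100$.

Suppose that $U=\operatorname{supp}\phi\setminus K$ is nonempty. Compare $\xi'$ with $\xi''=\xi+\partial^{\mathsf T}(\phi\mathbf 1_K)$. They agree on edges that do not meet $U$. Among the edges that meet $U$, the function $\xi''$ can be nonzero only on those going to $K$. There are fewer than $D|U|/4$ of these, because $K$ is closed. On the other hand, $\xi'$ is nonzero on every edge from $U$ to the complement of $K\cup U$. By (E1) there are at least $(1-\frac1{50}-\frac14)D|U|$ such edges. This contradicts the minimality of $\xi'$. Hence $\operatorname{supp}\phi\subset K$.

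It follows that $\xi'$ is supported on edges that meet $K$, and that on all of $W$
$$\omega^{\langle\xi,\varphi\rangle}=\omega^{\langle\xi',\varphi\rangle}\cdot\omega^{-\sum_{i\in K}\langle\phi(i),\,\beta_i(a_i,\alpha_i)\rangle}.$$

Now expand an element of $\mathcal R_K$ in characters of $\varphi$, which is possible over $\mathbb K$ because $p$ is odd. The last identity expresses it as a sum of terms $\omega^{\langle\xi',\varphi\rangle}\in\mathcal R_K$, with $\xi'$ a leader, multiplied by functions of $(a_i,\alpha_i)_{i\in K}$. Expand these functions in the monomials $\pi_U$ and in characters of $(\alpha_i)_{i\in K}$. ∎

### 7.3. Proof of part (b)

Put
$$\widetilde W=\{(x,y):\ x\in W,\ z_i(x,y)=0\text{ for all }i\in T(x)\},$$
and let $\widetilde W_T$ be its part with $T(x)=T$. Note that $0\in\widetilde W$.

Let $G$ have degree at most $\delta_0=\lfloor k/\log^2n\rfloor$ and vanish on $S_\tau$. We must show that $G(0)=0$. For large $n$ we have $w\delta_0\le k/4$.

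Since $k$ is a power of two, Lucas's theorem shows that, for $u\ge1$, the number $\binom{u-1}{k-1}$ is odd exactly when $k\mid u$. Consequently, every function $g$ of degree less than $k$ on $\mathbb F_2^{2k-1}$ satisfies
$$g(0)=\sum_{|U|=k}g(\mathbf 1_U).\tag5$$
Indeed, a monomial of degree $j<k$ contributes $\binom{2k-1-j}{k-1}$ to the right side, and this is odd only for $j=0$.

**Step 1. $G$ vanishes on $\widetilde W_T$ whenever $|T|\in\{k,2k,3k,4k,5k\}$.**

We know this for one of the five sizes. So it suffices to pass from a size $\tau'$ in the list to an adjacent size $\tau'\pm k$ in the list.

Let $T_0$ have this adjacent size, and let $(x_0,y_0)\in\widetilde W_{T_0}$. Choose a set $U_0$ of $2k-1$ indices, inside $T_0$ if $|T_0|>\tau'$ and disjoint from $T_0$ otherwise. Then $|T_0\cup U_0|\le6k$. For every $k$-subset $U\subset U_0$, the symmetric difference $T_0\triangle U$ has size $\tau'$.

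By $(*)$ there is an affine map $x\mapsto y(x)$ with
$$z_i(x,y(x))=a_i(x)\,z_i(x_0,y_0)\qquad(i\in T_0\cup U_0).$$
The pair $(x_0,y_0)$ satisfies these equations, so we can arrange that $y(x_0)=y_0$. If $x\in W$ and $T(x)\subset T_0\cup U_0$, then $(x,y(x))\in\widetilde W$. Hence $g(x)=G(x,y(x))$ vanishes on $W_{T_0\triangle U}$ for every $k$-subset $U\subset U_0$.

The function $g$ has degree at most $\delta_0$. On $W$, each of its monomials lies in $\mathcal R_K$ for a closed set $K$ with $|K|\le2w\delta_0<k$. By Lemma 9,
$$g=\sum_{\psi\in\Psi}g_\psi(a)\,\psi\quad\text{on }W,\qquad\deg g_\psi<k.$$
By Lemma 8, each $g_\psi$ vanishes at $a(x_0)+\mathbf 1_U$ for every $k$-subset $U\subset U_0$. By (5), it vanishes at $a(x_0)$. Thus $G(x_0,y_0)=g(x_0)=0$.

**Step 2. Eliminating $y$.**

Fix a set $I\subset[n]$ of size $k$, and put
$$G_0=G\cdot\pi_I\cdot\sum_{|U|<k}\pi_U.$$
When $|T(x)|=u\ge1$, the last factor equals $\sum_{j<k}\binom uj\equiv\binom{u-1}{k-1}\pmod2$. So it is the indicator of $k\mid u$. By Step 1, $G_0$ vanishes on $\widetilde W_T$ for **all** $T$ with $k\le|T|\le5k$. Also $G_0(0)=G(0)$, because $k\mid n$.

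Let $\mathcal D_\delta$ be the space of functions $Y\to\mathbb K$ of degree at most $\delta$, with $\mathcal D_{-1}=0$. Define a space of functions on $W$ by
$$\mathcal F_u=\sum_{J\supset I,\ |J|\le u}\pi_I\,\mathcal R_{\operatorname{cl}J}.$$
As a function on $W\times Y$, $G_0$ belongs to $\mathcal F_{2k+w\delta_0}\otimes\mathcal D_{\delta_0}$.

**Claim.** Let $u\le5k/2$ and $\delta\ge0$. Suppose that $H\in\mathcal F_u\otimes\mathcal D_\delta$ vanishes on $\widetilde W_T$ whenever $k\le|T|\le5k$. Then $H$ agrees on all of $\widetilde W$ with an element of $\mathcal F_{u+w}\otimes\mathcal D_{\delta-1}$.

*Proof of the claim.* By Lemma 9 we can write
$$H(x,y)=\sum_{U,\psi}\pi_U(x)\,\psi(x)\,H_{U,\psi}(y),\qquad H_{U,\psi}\in\mathcal D_\delta.$$
Here every pair $(U,\psi)$ with $H_{U,\psi}\neq0$ satisfies
$$I\subset U\subset\operatorname{cl}J\quad\text{and}\quad\psi\in\Psi\cap\mathcal R_{\operatorname{cl}J}\qquad\text{for some }J\supset I\text{ with }|J|\le u.\tag6$$
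In particular, $k\le|U|\le5k$.

Choose coordinates in each $E_i$, and write the coordinates of $z_i(x,y)$ as $\mu_{ij}(x)+\lambda_{ij}(y)$. For $T\subset[n]$ put
$$\mathcal I_T=\mathcal D_{\delta-1}+\sum_{i\in T}\sum_j\lambda_{ij}\mathcal D_{\delta-1}\ \subset\ \mathcal D_\delta.$$
These spaces increase with $T$ and do not depend on $x$.

Let $T\supset I$ with $|T|\le5k$, and let $x\in W_T$. By $(*)$, the functions $y\mapsto\lambda_{ij}(y)+\mu_{ij}(x)$ with $i\in T$ are part of an affine coordinate system on $Y$. The function $H(x,\cdot)$ vanishes wherever all of them vanish. So each of its monomials in these coordinates contains one of them, and $H(x,\cdot)\in\mathcal I_T$. This says that
$$\sum_\psi\psi(x)\sum_{U\subset T}H_{U,\psi}=0\quad\text{in }\mathcal D_\delta/\mathcal I_T,\qquad\text{for all }x\in W_T.$$
By Lemma 8, $\sum_{U\subset T}H_{U,\psi}\in\mathcal I_T$ for every $\psi$. Induction on $|T|$ now gives $H_{T,\psi}\in\mathcal I_T$ for all these $T$.

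Thus every nonzero coefficient has the form
$$H_{U,\psi}=H'+\sum_{i\in U}\sum_j\lambda_{ij}H'_{ij},\qquad H',H'_{ij}\in\mathcal D_{\delta-1}.$$
For $i\in U$, the identity $\pi_U(x)\lambda_{ij}(y)=\pi_U(x)\mu_{ij}(x)$ holds on all of $\widetilde W$. So we may replace $\lambda_{ij}(y)$ by $\mu_{ij}(x)$ in this term without changing its values on $\widetilde W$.

The form $\mu_{ij}$ is a sum of coordinates of $X$. Each such coordinate $x_e$ depends on a set $J_e$ of at most $w$ sites. With $J$ as in (6),
$$\pi_U\,\psi\,x_e\in\pi_I\,\mathcal R_{\operatorname{cl}(J\cup J_e)}\subset\mathcal F_{u+w}.$$
This proves the claim. ∎

Start from $G_0$ and apply the claim for $\delta=\delta_0,\delta_0-1,\dots,0$. The values on $\widetilde W$ never change, so the vanishing hypothesis persists. At every application, $u\le2k+2w\delta_0\le5k/2$. At the end we reach the zero function, since $\mathcal D_{-1}=0$. So $G_0$ vanishes on all of $\widetilde W$, and in particular
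$$G(0)=G_0(0)=0.$$
This proves Proposition 5 and completes the proofs of Theorems 1 and 2. ∎

## 8. Concluding remarks

**Intersecting families.** Map $x\in\{0,1\}^d$ to the $d$-subset of $[2d]$ with indicator vector $(x,\mathbf 1-x)$. Theorem 1 then gives, for some $t$, a uniform $t$-intersecting family on $2d$ points that cannot be split into fewer than $\exp(d/\log^Cd)$ families that are $(t+1)$-intersecting. This is Larman's combinatorial form of Borsuk's problem (see [Ka]).

**The remaining gap.** The reduction in Section 4 loses only constant factors. A version of Proposition 5 with $O(n)$ variables and equations, with $k/n$ a small enough constant, and with adherence degree $\Omega(n)$ would give $b(d)\ge c^d$ for some $c>1$. We leave this open.

## References

[ABV] A. Ashikhmin, A. Barg, S. Vlăduţ, Linear codes with exponentially many light vectors, *J. Combin. Theory Ser. A* 96 (2001).

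[AKKR] A. Akhiiarov, M. Koshelev, A. Kupavskii, A. Raigorodskii, A polynomial method over formal power series, arXiv:2610.39460.

[AlR] M. Alekhnovich, A. Razborov, Lower bounds for polynomial calculus: non-binomial case, *FOCS* 2001.

[ARo] N. Alon, Y. Roichman, Random Cayley graphs and expanders, *Random Structures Algorithms* 5 (1994).

[BD] B. Bagchi, B. Datta, Higher-dimensional analogues of the map coloring problem, *Amer. Math. Monthly* 120 (2013).

[BGIP] S. Buss, D. Grigoriev, R. Impagliazzo, T. Pitassi, Linear gaps between degrees for the polynomial calculus modulo distinct primes, *J. Comput. System Sci.* 62 (2001).

[BL] J. Bourgain, J. Lindenstrauss, On covering a set in $\mathbb R^N$ by balls of the same diameter, *Lecture Notes in Math.* 1469 (1991).

[Bo] K. Borsuk, Drei Sätze über die $n$-dimensionale euklidische Sphäre, *Fund. Math.* 20 (1933).

[CC] H. Chen, R. Cramer, Algebraic geometric secret sharing schemes and secure multi-party computations over small fields, *CRYPTO* 2006.

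[Ch] H. Chen, Ball packings with high chromatic numbers from strongly regular graphs, *Discrete Math.* 340 (2017).

[CLP] E. Croot, V. Lev, P. Pach, Progression-free sets in $\mathbb Z_4^n$ are exponentially small, *Ann. of Math.* 185 (2017).

[FW] P. Frankl, R. Wilson, Intersection theorems with geometric consequences, *Combinatorica* 1 (1981).

[Gl] A. Glazyrin, Contact graphs of ball packings, arXiv:1707.02526.

[Gr] B. Green, Sárközy's theorem in function fields, *Q. J. Math.* 68 (2017).

[GS] A. Garcia, H. Stichtenoth, On the asymptotic behaviour of some towers of function fields over finite fields, *J. Number Theory* 61 (1996).

[He] G. Hegedűs, Balancing sets of vectors, *Studia Sci. Math. Hungar.* 47 (2010).

[ILL] D. Ismailescu, S. Lee, T. Lee, A lower bound for the chromatic number of ball-packing graphs, arXiv:2611.23767.

[Ka] G. Kalai, Some old and new problems in combinatorial geometry I: around Borsuk's problem, *Surveys in Combinatorics 2015*.

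[KK] J. Kahn, G. Kalai, A counterexample to Borsuk's conjecture, *Bull. Amer. Math. Soc.* 29 (1993).

[KL] G. Kabatyanskii, V. Levenshtein, Bounds for packings on a sphere and in space, *Probl. Inform. Transm.* 14 (1978).

[Ma] H. Maehara, On configurations of solid balls in 3-space: chromatic numbers and knotted cycles, *Graphs Combin.* 23 (2007).

[NW] Z. Nie, A. Wang, Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry, *J. Combin. Theory Ser. A* 134 (2015).

[PK] P. Panteleev, G. Kalachev, Quantum LDPC codes with almost linear minimum distance, *IEEE Trans. Inform. Theory* 68 (2022).

[Ra] A. Raigorodskii, On a bound in Borsuk's problem, *Russian Math. Surveys* 54 (1999).

[Sc] O. Schramm, Illuminating sets of constant width, *Mathematika* 35 (1988).
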